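\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\qedclaim}{\hfill$\diamond$\medskip}

\title{Kadison--Singer and Linear Size Sparsifiers for VC Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The solution of the Kadison--Singer problem says that vectors $\bm v_i$ in isotropic position with squared lengths at most $\delta$ have signs $x_i$ with $\|\sum_i x_i\bm v_i\bm v_i^\top\|_{\op}\le O(\sqrt\delta)$. We prove that for any family of index sets of VC dimension $D$, a single signing achieves $O(\sqrt{D\delta})$ on all sets of the family at once. The bound does not depend on the dimension, the number of vectors or the number of sets.

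We also show that any decomposition of the $n\times n$ identity into PSD matrices has a reweighting with $O(nD/\eps^2)$ terms that preserves the partial sum over every set of the family up to $\eps$. It can be computed in polynomial time. This is a common generalization of the sparsification theorem of Batson, Spielman and Srivastava and of the sharp $\eps$-approximation theorem for VC classes. Our proof runs one barrier per set and replaces the union bound over the sets by a separate chaining argument for each entry of the inverse barrier.
\end{abstract}

\section{Introduction}

\emph{Discrepancy theory} provides a general way of making a large object small: color its parts with $\pm1$ so that the two color classes look alike, drop one class and repeat. In the classical setting the object is a set system $\cS\subseteq 2^{[m]}$. Its \emph{VC dimension} is the largest size of a set $J\subseteq[m]$ for which $\{S\cap J:S\in\cS\}=2^J$. If the VC dimension is $D$, then there is a sample of $O(D/\eps^2)$ points that represents the relative size of every $S\in\cS$ up to an error of $\eps$. Such \emph{$\eps$-approximations} go back to Vapnik and Chervonenkis~\cite{VC}, and the bound without logarithmic factors can be found in~\cite{Tal,LLS}. In the language of colorings, $m=1/\delta$ points of weight $\delta$ have signs with discrepancy $O(\sqrt{D\delta})$ on every set.

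In the spectral setting the object is a sum $\sum_{i=1}^m\bm A_i=\bm I_n$ of PSD matrices. Batson, Spielman and Srivastava~\cite{BSS} proved that $O(n/\eps^2)$ reweighted terms approximate the sum up to $\eps$; see~\cite{CHS} for terms of higher rank. The corresponding statement about colorings is Weaver's form~\cite{Wea} of the \emph{Kadison--Singer problem}, which was solved by Marcus, Spielman and Srivastava~\cite{MSS}: if $\tr[\bm A_i]\le\delta$, then some signed sum has operator norm $O(\sqrt\delta)$; see~\cite{Bra} for higher rank. Random choices lose a logarithmic factor in both results.

Reis and Rothvoss~\cite{RR20} set out to connect the two theories. They showed that the convex body of good fractional colorings is close to most of the Gaussian measure, and they obtained linear size sparsifiers from a partial coloring algorithm. They also asked for ways to prove that small non-polyhedral bodies of this kind have large measure. Much has happened since. Akbas and Sra~\cite{AS1} proved a small-ball estimate that settles the Matrix Spencer Conjecture. Guo, Fang and Lu~\cite{GFL}, building on Smirnov and Vershynin~\cite{SV}, proved the Koml\'os Conjecture by showing that a symmetric convex body contains a signing as soon as it carries a sufficiently smooth density. Akbas and Sra~\cite{AS2} combined these two results into a new proof of Kadison--Singer, and Ezeunala and Jiang~\cite{EJ} found a polynomial time algorithm for it.

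In this paper we consider the problem that contains both settings. Every element $i\in[m]$ carries a matrix $\bm A_i$, and we want one coloring for which
\[
\max_{S\in\cS}\Big\|\sum_{i\in S}x_i\bm A_i\Big\|_{\op}
\]
is small. For example, the $\bm A_i$ may come from the edges of a graph, each edge may have a few numerical attributes, and $S$ may be a range query on the attributes that is posed only after the graph has been sparsified.

To see the difficulty, note that a family of VC dimension $D$ can have $m^{\Theta(D)}$ members. Matrix concentration with a union bound gives $O(\sqrt{\delta(\log n+D\log m)})$. One can also form one diagonal block per set, but this multiplies traces and ranks by up to $|\cS|$, and the higher rank theorem of Kathuria~\cite{Kat} still leaves a factor of $\sqrt{D\log m}$. Akbas and Sra~\cite{AS2} treat the prefixes of a fixed ordering and lose a factor of $\log m$. In the scalar case the logarithm is removed by chaining with respect to the measure of the points. For matrices there is no single such measure: each unit vector $\bm u$ has its own measure $i\mapsto\bm u^\top\bm A_i\bm u$, and two sets that are close for one direction can be far apart for another. To our knowledge, no bound independent of $m$ and $n$ was known even for halfplanes.

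\paragraph{Notation.}
For a symmetric matrix $\bm A$ we write $|\bm A|:=(\bm A^2)^{1/2}$, and $\preceq$ is the PSD order. The symbol $\|\cdot\|_2$ denotes the Euclidean norm of all entries of a vector, a matrix or a tuple of matrices. The standard Gaussian measure on $\R^m$ is $\gamma_m$. The letters $C,c>0$ stand for universal constants that may change from line to line. Throughout, $D\ge1$.

\subsection{Our contribution}

We prove that the logarithmic factors are not needed.

\begin{theorem}\label{thm:signs}
Let $\bm A_1,\dots,\bm A_m\in\R^{n\times n}$ be symmetric with $\sum_i|\bm A_i|\preceq\bm I_n$ and $\tr[|\bm A_i|]\le\delta$ for all $i$. Let $\cS\subseteq2^{[m]}$ have VC dimension at most $D$. Then there is an $\bm x\in\{-1,1\}^m$ with
\[
\Big\|\sum_{i\in S}x_i\bm A_i\Big\|_{\op}\le C\sqrt{D\delta}\qquad\text{for all }S\in\cS .
\]
\end{theorem}

For $\cS=\{[m]\}$ this is the Kadison--Singer theorem, and for $n=1$ it is the classical bound for VC classes. Neither result is used in the proof. The body of good fractional colorings is large as well, and here no assumption on the traces is needed.

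\begin{theorem}\label{thm:measure}
Let $\bm A_1,\dots,\bm A_m\in\R^{n\times n}$ be symmetric with $\sum_i|\bm A_i|\preceq\bm I_n$, and let $\cS\subseteq2^{[m]}$ have VC dimension at most $D$. Then
\[
K:=\Big\{\bm x\in\R^m:\Big\|\sum_{i\in S}x_i\bm A_i\Big\|_{\op}\le\sqrt{Dn/m}\ \ \forall S\in\cS\Big\}
\]
satisfies $\gamma_m(K)\ge e^{-Cm}$.
\end{theorem}

The case $\cS=\{[m]\}$ is Conjecture~1 of~\cite{RR20}; that case can also be derived from~\cite{AS1,AS2}. Because of Theorem~\ref{thm:measure}, the sparsification scheme of~\cite{RR20} can be run with the constraints for all sets in place.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
{\sc Range Sparsification Algorithm}\vspace{1mm}\hrule\vspace{2mm}
{\bf Input:} PSD matrices with $\sum_{i=1}^m\bm A_i=\bm I_n$, a list $\cS$ of sets with VC dimension at most $D$, and $\eps\in(0,1)$.\\
{\bf Output:} Weights $\bm s\in\R^m_{\ge0}$.\vspace{2mm}\hrule\vspace{2mm}
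(1) Add $[m]$ to $\cS$ and start with $\bm s:=(1,\dots,1)$.\\
(2) WHILE $J:=\supp(\bm s)$ has more than $C_1nD/\eps^2$ elements DO\\
\hspace*{5mm}(3) Let $K:=\{\bm x\in\R^J:\|\sum_{i\in S\cap J}x_is_i\bm A_i\|_{\op}\le C_2\sqrt{Dn/|J|}\ \ \forall S\in\cS\}$.\\
\hspace*{5mm}(4) Find $\bm x\in K\cap[-1,1]^J$ with at least $|J|/4$ entries equal to $-1$.\\
\hspace*{5mm}(5) Multiply $s_i$ by $1+x_i$ for all $i\in J$.
\end{minipage}}
\end{center}

\begin{theorem}\label{thm:sparse}
For suitable constants $C_1,C_2$, the {\sc Range Sparsification Algorithm} makes $O(\log m)$ iterations and can be implemented in randomized time polynomial in the input size. Its output satisfies $|\supp(\bm s)|\le O(nD/\eps^2)$ and
\[
\Big\|\sum_{i\in S}s_i\bm A_i-\sum_{i\in S}\bm A_i\Big\|_{\op}\le\eps\qquad\text{for all }S\in\cS.
\]
\end{theorem}

As an illustration, let $G$ be a graph on $n$ nodes whose edges are labeled with points of $\R^k$. Then there is a weighted subgraph $H$ with $O(nk/\eps^2)$ edges so that for every halfspace, ball or axis-parallel box $S$, the Laplacians of the edges with labels in $S$ satisfy $-\eps\bm L_G\preceq\bm L_H(S)-\bm L_G(S)\preceq\eps\bm L_G$. The error cannot be made relative to $\bm L_G(S)$, since a range may contain a single edge.

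For constant $D$ the bounds $\sqrt\delta$ and $n/\eps^2$ are best possible already for one set; see~\cite{BSS}. In Section~\ref{sec:lower} we show that Theorem~\ref{thm:signs} is also tight for $C\log(1/\delta)\le D\le1/\delta$, and that Theorem~\ref{thm:sparse} is tight for small $\eps$ and $D\ge C\log(1/\eps)$. Our proof of Theorem~\ref{thm:signs} does not give a polynomial time algorithm.

\section{Preliminaries}

We collect the tools from the literature and one chaining lemma.

\paragraph{Covering numbers.}
It is convenient to allow more general objects than sets. A \emph{multiplier} is a tuple $f=(f(1),\dots,f(m))$ of symmetric $n\times n$ matrices with $\|f(k)\|_{\op}\le1$. A probability vector $\mu$ on $[m]$ defines the distance
\[
d_\mu(f,g):=\frac12\sum_{k=1}^m\mu(k)\,\|f(k)-g(k)\|_{\op}\in[0,1].
\]
We say that a finite family $\cF$ of multipliers has \emph{dimension at most $D$} if for every $\mu$ and every integer $L\ge0$ there is a net $\cF_L\subseteq\cF$ with $|\cF_L|\le2^{DL}$ so that each $f\in\cF$ is within distance $2^{-L}$ of $\cF_L$.

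\begin{theorem}[Haussler~\cite{Hau}]\label{thm:haussler}
Let $\cS$ have VC dimension at most $D$, let $\mu$ be a probability measure and let $0<\eps\le1$. A subfamily of $\cS$ with $\mu(S\triangle S')>\eps$ for all distinct members has size at most $e(D+1)(2e/\eps)^D$.
\end{theorem}

Taking maximal such subfamilies, we see that for any fixed multiplier $f$ the multipliers $k\mapsto\bm1_S(k)f(k)$ with $S\in\cS$ form a family of dimension at most $6D$.

\paragraph{Colorings.}
We use the signing theorem of Guo, Fang and Lu~\cite{GFL} in the following elementary form.

\begin{theorem}[Karingula and Lovett~{\cite[Lemma 1.4]{KL}}]\label{thm:KL}
Let $\bm v_1,\dots,\bm v_m$ be vectors and let $\bm z$ be a finitely supported random vector. Suppose that $\bm z$ and $\bm z+6\bm v_i$ have total variation distance at most $\frac13$ for each $i$. Then there is an $\bm x\in\{-1,1\}^m$ so that $\E[\bm z]+\sum_ix_i\bm v_i$ lies in the convex hull of the support of $\bm z$.
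\end{theorem}

\begin{theorem}[Reis and Rothvoss~\cite{RR23}]\label{thm:partial}
For each constant $a>0$ there is a constant $C_a$ with the following property. Given a separation oracle for a symmetric convex set $K\subseteq\R^m$ with $\gamma_m(K)\ge e^{-am}$, one can find in randomized polynomial time an $\bm x\in C_aK\cap[-1,1]^m$ with at least $m/2$ entries in $\{-1,1\}$.
\end{theorem}

\paragraph{Scores.}
A \emph{score} of a bounded random vector $\bm y\in\R^m$ is a square integrable random vector $\bm\psi$ on the same probability space with
\[
\E\Big[\frac{\partial u}{\partial y_i}(\bm y)\Big]=\E[u(\bm y)\psi_i]\qquad\text{for all }i\in[m]\text{ and }u\in C^1(\R^m).
\]
If a score exists, then $\bm y$ has a weakly differentiable density $\varphi$ whose logarithmic gradient is $-\E[\bm\psi\mid\bm y]$. So $\E[\psi_i^2]$ bounds the \emph{Fisher information} in direction $i$.

From now on, $\zeta_1,\zeta_2,\dots$ are independent with density $\cos^2(\pi\zeta/2)$ on $[-1,1]$. Integration by parts shows that $\pi\tan(\pi\zeta_t/2)$ is a score of $\zeta_t$, also for Lipschitz test functions. It has mean $0$ and variance $\pi^2$.

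\paragraph{Chaining.}
Let $\cF$ have dimension at most $D$ and let $d=d_\mu$, where $\mu$ has full support. For a function $u$ from $\cF$ to a Euclidean space, consider the \emph{H\"older norm}
\[
\|u\|_{d,\alpha}:=\max\Big\{\max_f\|u(f)\|_2,\ \max_{f\ne g}\frac{\|u(f)-u(g)\|_2}{d(f,g)^\alpha}\Big\}.
\]
It is nondecreasing in $\alpha$ because $d\le1$. Ordinary chaining loses a little in the exponent $\alpha$, and we will have to feed its output back into its input. Hence we let the exponent decrease slowly with time, a device that is known from transport equations~\cite{BC}. Suppose that the time steps $t=1,\dots,N$ are divided into $T$ consecutive \emph{rounds}. Set
\[
\alpha_r:=\frac14-\frac r{8T}\in\Big[\frac18,\frac14\Big].
\]
We write $\alpha(t):=\alpha_r$ if step $t$ belongs to round $r\in[T]$, and $\alpha(0):=\frac14$.

\begin{lemma}\label{lem:chain}
Assume that $d(f,g)>2^{-T}$ for all distinct $f,g\in\cF$. Let $u_t(f)=\sum_{t'\le t}\zeta_{t'}w_{t'}(f)$, where $w_t(f)$ is a bounded function of $\zeta_1,\dots,\zeta_{t-1}$ with values in a Euclidean space. Let $\sigma$ be a random variable so that almost surely, for every round $r$ and all $f,g\in\cF$,
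\[
\sum_{t\text{ in round }r}\|w_t(f)\|_2^2\le\frac{\sigma^2}T
\quad\text{and}\quad
\sum_{t\text{ in round }r}\|w_t(f)-w_t(g)\|_2^2\le\frac{\sigma^2}T\,d(f,g)^{2\alpha_r}.
\]
Then $\E\big[\max_t\|u_t\|_{d,\alpha(t)}^4\big]\le CD^2\,\E[\sigma^4]$.
\end{lemma}

Note that $\sigma$ may depend on the whole sequence $\zeta_1,\dots,\zeta_N$. The proof is in Appendix~\ref{app}.

\section{Main technical result}\label{sec:main}

All three theorems follow from the existence of a smooth distribution on the good fractional colorings.

\begin{theorem}\label{thm:main}
Let $\bm V_1,\dots,\bm V_m\in\R^{n\times n}$ be PSD with $\sum_i\bm V_i^2\preceq\bm I_n$ and $\tr[\bm V_i^2]\le\delta$. Let $\cF$ be a family of multipliers of dimension at most $D$. Then there is a bounded random vector $\bm z\in\R^m$ with a score $\bm\psi$ so that $\E[\bm z]=\bm0$, $\E[z_i^2]\le2$ and $\E[\psi_i^2]\le61$ for all $i$, and always
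\[
\Big\|\sum_{i=1}^mz_i\bm V_if(i)\bm V_i\Big\|_{\op}\le C\sqrt{D\delta}\qquad\text{for all }f\in\cF.
\]
\end{theorem}

We begin with three normalizations. If $\delta>1$, then $\bm z=(\zeta_1,\dots,\zeta_m)$ works, so assume $\delta\le1$. We may assume $\sum_i\bm V_i^2=\bm I_n$: split the missing part into PSD matrices of trace at most $\delta$, let all multipliers vanish on the new indices, and discard the new coordinates at the end. Finally we may assume $\cF=-\cF$, at the cost of replacing $D$ by $D+1$. Define
\[
K_0:=\Big\{\bm x\in\R^m:\Big\|\sum_ix_i\bm V_if(i)\bm V_i\Big\|_{\op}\le2\sqrt\delta\ \ \forall f\in\cF\Big\}
\quad\text{and}\quad\rho:=\frac\theta{\sqrt D},
\]
where $\theta\le\frac18$ is a small universal constant.

The plan is to run a random walk that ends in $K_0$ for \emph{every} outcome and that is nevertheless close to a vector of independent noise. The walk has $T$ rounds, and in each round it updates the coordinates $1,\dots,m$ in turn. So there are $N=mT$ steps, and we write $k(t)$ for the coordinate that is updated in step $t$. The only freedom is a \emph{speed} $\chi_t\in[0,1]$, which will be a Lipschitz function of $\zeta_1,\dots,\zeta_{t-1}$. We set
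\[
\xi_t:=\frac\rho{\sqrt T}\,\chi_t\zeta_t\qquad\text{and}\qquad x_j:=\sum_{t:k(t)=j}\xi_t .
\]
To measure the distance from independent noise, we shift the noise of one coordinate. Let
\[
\partial_i:=\frac1{\rho\sqrt T}\sum_{t:k(t)=i}\frac\partial{\partial\zeta_t}.
\]
Then almost everywhere $\partial_ix_j=(1-b_i)\bm1_{i=j}+\eta_{ij}$, where
\[
b_i:=\frac1T\sum_{t:k(t)=i}(1-\chi_t)\qquad\text{and}\qquad\eta_{ij}:=\frac\rho{\sqrt T}\sum_{t:k(t)=j}\zeta_t\,\partial_i\chi_t .
\]
At full speed both error terms would vanish. We can make them small on average with respect to any given weights.

\begin{lemma}\label{lem:walk}
If $\theta$ is small enough, then for every probability vector $\bm p$ on $[m]$ there are a number $T$ and Lipschitz speeds $\chi_t$ so that always $\bm x\in K_0$ and
\[
\sum_{i=1}^mp_i\,\E\Big[b_i^2+\sum_{j=1}^m\eta_{ij}^2\Big]\le\frac1{48}.
\]
\end{lemma}

This lemma is proved in Section~\ref{sec:walk}. To deduce the theorem, we add up independent walks at geometrically decreasing scales, so that the error terms of each walk are absorbed by the smaller ones.

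\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a number $J>0$ \emph{attainable} if there is a bounded random vector $\bm y\in2K_0$ with a score $\bm\psi$ so that $\E[\bm y]=\bm0$, $\E[y_i^2]\le2\rho^2$ and $\E[\psi_i^2]\le J$ for all $i$. A small multiple of $(\zeta_1,\dots,\zeta_m)$ shows that some finite $J$ is attainable.

\medskip\noindent{\bf Claim.} \emph{If $J$ is attainable, then so is $J':=30/\rho^2+J/2$.}

\noindent{\bf Proof of Claim.}
Let $(\bm y,\bm\psi)$ attain $J$. Fix a probability vector $\bm p$, let $\bm x$ be an independent walk from Lemma~\ref{lem:walk}, and put $\bm y':=\bm x+\bm y/2$. Then $\bm y'\in2K_0$, $\E[\bm y']=\bm0$ and $\E[(y_i')^2]\le\rho^2+\rho^2/2$.

Let $u\in C^1(\R^m)$ have partial derivatives $u_1,\dots,u_m$. Integration by parts in the variables $\zeta_t$ gives
\[
\E\Big[(1-b_i)u_i(\bm y')+\sum_j\eta_{ij}u_j(\bm y')\Big]=\E[u(\bm y')\Lambda_i],\qquad
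\Lambda_i:=\frac1{\rho\sqrt T}\sum_{t:k(t)=i}\pi\tan\frac{\pi\zeta_t}2,
\]
and $\E[\Lambda_i^2]=\pi^2/\rho^2$. Conditioned on the walk, $u_j(\bm y')$ has the same expectation as $2u(\bm y')\psi_j$. Hence
\[
\psi_i':=\Lambda_i+2b_i\psi_i-2\sum_j\eta_{ij}\psi_j
\]
defines a score of $\bm y'$. For $j\ne l$, the sums $\eta_{ij}$ and $\eta_{il}$ consist of martingale differences from disjoint sets of steps, so $\E[\eta_{ij}\eta_{il}]=0$. Since $\bm\psi$ is independent of the walk, we obtain
\[
\sum_ip_i\,\E[(\psi_i')^2]\le\frac{3\pi^2}{\rho^2}+12J\sum_ip_i\,\E\Big[b_i^2+\sum_j\eta_{ij}^2\Big]\le\frac{30}{\rho^2}+\frac J4<J'.
\]
Now consider finite mixtures of the pairs $(\bm y',\bm\psi')$ for different $\bm p$. A mixture is again a random vector with a score, and the resulting vectors $(\E[(\psi_i')^2])_{i\in[m]}$ form a convex set. If this set missed $(-\infty,J')^m$, then a separating hyperplane would give a probability vector $\bm p$ that contradicts the last display. \qedclaim

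After finitely many applications of the claim, $61/\rho^2$ is attainable. If $\bm y$ attains it, then $\bm z:=\bm y/\rho$ has the score $\rho\bm\psi$ and satisfies the norm bound $4\sqrt\delta/\rho=(4/\theta)\sqrt{D\delta}$.
\end{proof}

\section{Analysis of the walk}\label{sec:walk}

In this section we prove Lemma~\ref{lem:walk}. For each multiplier $f$ we maintain an inverse barrier matrix, defined by $\bm B_0(f):=\bm I_n$ and
\[
\bm B_t(f):=\bm B_{t-1}(f)+\frac{\xi_t}{\sqrt\delta}\,\bm B_{t-1}(f)\,\bm V_kf(k)\bm V_k\,\bm B_{t-1}(f),\qquad k=k(t).
\]
This is a version of the barrier of~\cite{BSS} in which the barrier moves by a matrix, so that its inverse is a martingale. A similar idea appears in the online sampling algorithm of Cohen, Musco and Pachocki~\cite{CMP}. The \emph{entries}
\[
\bm Z^t_{jl}(f):=\frac1{\sqrt\delta}\,\bm V_j\bm B_t(f)\bm V_l,\qquad j,l\in[m],
\]
satisfy $\bm Z^t_{lj}=(\bm Z^t_{jl})^\top$ and the closed recursion
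\begin{equation}\label{eq:rec}
\bm Z^t_{jl}(f)=\bm Z^{t-1}_{jl}(f)+\xi_t\,\bm Z^{t-1}_{jk}(f)\,f(k)\,\bm Z^{t-1}_{kl}(f),\qquad k=k(t).
\end{equation}
We will stop coordinate $k$ when row $k$ of this array becomes large. Then no barrier is ever crossed, however many there are. What has to be shown is that a given row rarely becomes large, and for that purpose every entry may use its own metric on $\cF$.

\paragraph{A metric for each entry.}
Let $\kappa(j,l):=\|\bm Z^0_{jl}\|_2^2=\tr[\bm V_j^2\bm V_l^2]/\delta$. This is a symmetric nonnegative matrix with row sums at most $1$.

\begin{lemma}\label{lem:kernel}
There are a positive vector $\bm q\ge\bm p$ with $\sum_jq_j\le4$ and a stochastic $m\times m$ matrix $\nu$ with positive entries so that for all $j,l$,
\[
\kappa(j,l)\le7\nu(j,l),\qquad\sum_k\nu(j,k)\nu(k,l)\le4\nu(j,l),\qquad q_j\nu(j,l)=q_l\nu(l,j).
\]
\end{lemma}

\begin{proof}
The vector $\bm q:=\sum_{h\ge0}2^{-h}\kappa^h(\bm p+\frac1m\bm1)$ has sum at most $4$ and satisfies $\kappa\bm q\le2\bm q$. Therefore the matrix
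\[
P(j,l):=\frac14\Big(\kappa(j,l)+\kappa(j,l)\frac{q_l}{q_j}+\frac{q_l}{\sum_iq_i}\Big)
\]
has row sums at most $1$. Increase its diagonal to make it stochastic. Then $P$ is positive and reversible with respect to $\bm q$, and so is the stochastic matrix $\nu:=\frac6{\pi^2}\sum_{h\ge1}h^{-2}P^h$. Entrywise we have $\kappa\le4P\le7\nu$. The inequality $\nu^2\le4\nu$ follows from
\[
\sum_{a+b=h}\frac1{a^2b^2}=\frac1{h^2}\sum_{a+b=h}\Big(\frac1a+\frac1b\Big)^2\le\frac4{h^2}\cdot\frac{\pi^2}6 .\qedhere
\]
\end{proof}

Let $\omega_{jl}$ be the probability vector on $[m]$ with $\omega_{jl}(k)$ proportional to $\nu(j,k)\nu(k,l)$. By Lemma~\ref{lem:kernel} we have $\omega_{jl}=\omega_{lj}$ and
\begin{equation}\label{eq:omega}
\frac1{\nu(j,l)\,\omega_{jl}(k)}\le\frac4{\nu(j,k)\,\nu(k,l)}=\frac{4q_j}{q_k\,\nu(k,j)\,\nu(k,l)} .
\end{equation}
Define probability vectors $\mu_{jl}$ by the equations
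\begin{equation}\label{eq:mu}
\mu_{jl}=\frac13\sum_k\omega_{jl}(k)\,(\bm e_k+\mu_{jk}+\mu_{kl}).
\end{equation}
The right hand side is a contraction with factor $\frac23$ for the largest $\ell_1$-distance. So there is a unique solution; it has full support and satisfies $\mu_{jl}=\mu_{lj}$. We write $d_{jl}$ for the metric defined by $\mu_{jl}$, and $\|\cdot\|_{jl,\alpha}$ for its H\"older norm. Fix $T$ so large that $d_{jl}(f,g)>2^{-T}$ for all $j,l$ and all $f\ne g$. The metrics are designed to fit the product in~\eqref{eq:rec}.

\begin{lemma}\label{lem:product}
Fix $j,l$ and $0<\alpha\le\frac14$. For $k\in[m]$ let $w_k(f)=u_k(f)f(k)v_k(f)$, where $u_k,v_k$ are matrix-valued functions on $\cF$ with $\|u_k\|_{jk,\alpha}\|v_k\|_{kl,\alpha}\le a_k$. Set $\sigma:=(\sum_ka_k^4/\omega_{jl}(k))^{1/4}$. Then
\[
\sum_k\|w_k(f)\|_2^2\le\sigma^2\qquad\text{and}\qquad\sum_k\|w_k(f)-w_k(g)\|_2^2\le C\sigma^2d_{jl}(f,g)^{2\alpha}.
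\]
The same holds if the values of one of $u_k,v_k$ are tuples of matrices.
\end{lemma}

\begin{proof}
The first sum is at most $\sum_ka_k^2\le\sigma^2$ by Cauchy--Schwarz. For the second one, let $\Delta_k:=\frac12\|f(k)-g(k)\|_{\op}+d_{jk}(f,g)+d_{kl}(f,g)$. Changing the three factors one at a time gives $\|w_k(f)-w_k(g)\|_2\le4a_k\Delta_k^\alpha$. By Cauchy--Schwarz, Jensen's inequality and~\eqref{eq:mu},
\[
\sum_ka_k^2\Delta_k^{2\alpha}\le\sigma^2\Big(\sum_k\omega_{jl}(k)\Delta_k^{4\alpha}\Big)^{1/2}\le\sigma^2\Big(\sum_k\omega_{jl}(k)\Delta_k\Big)^{2\alpha}=\sigma^2\big(3d_{jl}(f,g)\big)^{2\alpha}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
Define the size of an entry, the size of a row and the speed by
\begin{gather*}
H_{jl}(t):=\max_{0\le t'\le t}\|\bm Z^{t'}_{jl}\|_{jl,\alpha(t')},\qquad
R_j(t):=\Big(\sum_l\frac{H_{jl}(t)^4}{\nu(j,l)}\Big)^{1/4},\\
\chi_t:=\min\big\{1,\max\{0,\,4-R_{k(t)}(t-1)\}\big\}.
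\end{gather*}
By induction on $t$, all these quantities are Lipschitz functions of $(\zeta_1,\dots,\zeta_N)\in[-1,1]^N$. In particular they and their derivatives are bounded, so all expectations below are finite. We have $H_{jl}=H_{lj}$, and $R_j(t)$ is nondecreasing in $t$ with $R_j(0)^4=\sum_l\kappa(j,l)^2/\nu(j,l)\le7$.

Let $t_k$ be the last time in $\{0,\dots,N\}$ with $R_k(t_k)\le4$, and put $\hat H_{kl}:=H_{kl}(t_k)$. Then
\begin{equation}\label{eq:hat}
\sum_l\frac{\hat H_{kl}^4}{\nu(k,l)}\le4^4\qquad\text{for every }k.
\end{equation}
Consider a step $t$ with $k(t)=k$. If $R_k(t-1)>4$, then $\chi_t$ and its derivatives vanish. Otherwise we call the step \emph{active}, and in that case for all $j,l$,
\begin{equation}\label{eq:active}
\|\bm Z^{t-1}_{jk}\|_{jk,\alpha(t)}\le\hat H_{kj}\qquad\text{and}\qquad\|\bm Z^{t-1}_{kl}\|_{kl,\alpha(t)}\le\hat H_{kl}.
\end{equation}
We prove three claims. Claim~I shows that the walk is safe, Claim~II controls $b_i$ and Claim~III controls $\eta_{ij}$.

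\medskip\noindent{\bf Claim I.} \emph{One always has $\bm x\in K_0$.}

\noindent{\bf Proof of Claim I.}
Fix $f$ and an active step $t$ with $k=k(t)$. Assume inductively that $\bm B:=\bm B_{t-1}(f)\succ0$. From $\sum_l\bm V_l^2=\bm I_n$ and Cauchy--Schwarz we get
\[
\|\bm V_k\bm B\|_2^2=\delta\sum_l\|\bm Z^{t-1}_{kl}(f)\|_2^2\le\delta R_k(t-1)^2\le16\delta .
\]
Hence $\|\bm V_k\bm B\bm V_k\|_{\op}\le4\delta$. Let $\bm Y:=\xi_t\bm V_kf(k)\bm V_k/\sqrt\delta$ and $\bm X:=\bm B^{1/2}\bm Y\bm B^{1/2}$. Then $\|\bm X\|_{\op}\le4\sqrt\delta\,|\xi_t|\le\frac12$, so $\bm B_t(f)=\bm B^{1/2}(\bm I_n+\bm X)\bm B^{1/2}\succ0$. Using $(\bm I_n+\bm X)^{-1}\preceq\bm I_n-\bm X+2\bm X^2$ we find
\[
\bm B_t(f)^{-1}\preceq\bm B^{-1}-\bm Y+2\bm Y\bm B\bm Y\preceq\bm B^{-1}-\bm Y+8\xi_t^2\bm V_k^2 .
\]
Steps that are not active change nothing. For each $k$, the values $\xi_t^2$ with $k(t)=k$ sum to at most $\rho^2$. Adding up all steps gives
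\[
0\prec\bm B_N(f)^{-1}\preceq(1+8\rho^2)\bm I_n-\frac1{\sqrt\delta}\sum_kx_k\bm V_kf(k)\bm V_k .
\]
The claim follows since $8\rho^2\le1$ and $\cF=-\cF$. \qedclaim

\noindent{\bf Claim II.} \emph{For every $j$ one has $\Pr[R_j(N)>3]\le C\theta^4$.}

\noindent{\bf Proof of Claim II.}
Let $U_{jl}:=\max_t\|\bm Z^t_{jl}-\bm Z^0_{jl}\|_{jl,\alpha(t)}$. Each round has exactly one step for each $k$. By~\eqref{eq:active} and Lemma~\ref{lem:product} with $a_k=\hat H_{kj}\hat H_{kl}$, the martingale in~\eqref{eq:rec} satisfies the hypothesis of Lemma~\ref{lem:chain} with $\sigma^4=C\rho^4\sum_ka_k^4/\omega_{jl}(k)$. As $D^2\rho^4=\theta^4$, this gives
\[
\E[U_{jl}^4]\le C\theta^4\,\E\Big[\sum_k\frac{\hat H_{kj}^4\hat H_{kl}^4}{\omega_{jl}(k)}\Big].
\]
Set $U_j:=(\sum_lU_{jl}^4/\nu(j,l))^{1/4}$. By~\eqref{eq:omega}, \eqref{eq:hat} and $\hat H_{kj}\le H_{jk}(N)$,
\[
\E[U_j^4]\le C\theta^4\,\E\Big[\sum_k\frac{\hat H_{kj}^4}{\nu(j,k)}\sum_l\frac{\hat H_{kl}^4}{\nu(k,l)}\Big]\le C\theta^4\,\E[R_j(N)^4].
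\]
The triangle inequality gives $R_j(N)\le R_j(0)+U_j\le2+U_j$. For small $\theta$ we can rearrange to $\E[U_j^4]\le C\theta^4$, and Markov's inequality finishes the argument. \qedclaim

Next we repeat this estimate for derivatives. Write $\nabla:=(\sqrt{q_i}\,\partial_i)_{i\in[m]}$, so that $\nabla\bm Z^t_{jl}(f)$ is a tuple of $m$ matrices. Statements about derivatives are meant almost everywhere. Define
\[
G_{jl}:=\max_t\|\nabla\bm Z^t_{jl}\|_{jl,\alpha(t)},\qquad
\Gamma_j:=\Big(\sum_l\frac{G_{jl}^4}{\nu(j,l)}\Big)^{1/4},\qquad
\Phi:=\sum_j\frac{\Gamma_j^4}{q_j}.
\]
Again $G_{jl}=G_{lj}$. Every Lipschitz map $F$ into a Euclidean space satisfies $\|\nabla(\|F\|_2)\|_2\le\|\nabla F\|_2$, and the gradient of a finite maximum agrees almost everywhere with the gradient of one of its terms. Hence $\|\nabla H_{kl}(t)\|_2\le G_{kl}$. By the chain rule and H\"older's inequality,
\begin{equation}\label{eq:chi}
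\|\nabla\chi_t\|_2\le\|\nabla R_k(t-1)\|_2\le\Gamma_k\qquad\text{for }k=k(t).
\end{equation}

\medskip\noindent{\bf Claim III.} \emph{One has $\E[\Phi]\le C$.}

\noindent{\bf Proof of Claim III.}
We differentiate~\eqref{eq:rec}. With $k=k(t)$, and with all entries on the right taken at time $t-1$ and at $f$, the result is
\begin{align*}
\nabla\bm Z^t_{jl}-\nabla\bm Z^{t-1}_{jl}
={}&\frac{\chi_t}T\sqrt{q_k}\,\bm e_k\otimes\bm Z_{jk}f(k)\bm Z_{kl}\\
&+\frac{\rho\,\zeta_t}{\sqrt T}\Big(\nabla\chi_t\otimes\bm Z_{jk}f(k)\bm Z_{kl}+\chi_t(\nabla\bm Z_{jk})f(k)\bm Z_{kl}+\chi_t\bm Z_{jk}f(k)\nabla\bm Z_{kl}\Big).
\end{align*}
Only active steps contribute, and $\nabla\bm Z^0_{jl}=0$.

Within one round, the terms of the first line occupy different components of the tuple. By Lemma~\ref{lem:product} with $a_k=\sqrt{q_k}\hat H_{kj}\hat H_{kl}$, their sum over round $r$, or over a part of it, has $\|\cdot\|_{jl,\alpha_r}$-norm at most $\frac CT(\sum_ka_k^4/\omega_{jl}(k))^{1/4}$. This bound persists for the smaller exponents of later rounds, and there are $T$ rounds.

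The second line is a martingale difference. We apply Lemma~\ref{lem:product} to each of its three terms, using~\eqref{eq:active} and~\eqref{eq:chi}, and then Lemma~\ref{lem:chain}. Altogether,
\[
\E[G_{jl}^4]\le C\,\E\Big[\sum_k\frac{q_k^2\hat H_{kj}^4\hat H_{kl}^4+\theta^4\big(\Gamma_k^4\hat H_{kj}^4\hat H_{kl}^4+G_{kj}^4\hat H_{kl}^4+\hat H_{kj}^4G_{kl}^4\big)}{\omega_{jl}(k)}\Big].
\]
Divide by $q_j\nu(j,l)$ and sum over $j$ and $l$. By~\eqref{eq:omega} the denominator can be replaced by $q_k\nu(k,j)\nu(k,l)$; this is where reversibility is needed. For fixed $k$ the sums over $j$ and $l$ now factor, and~\eqref{eq:hat} yields
\[
\E[\Phi]\le C\sum_kq_k+C\theta^4\,\E\Big[\sum_k\frac{\Gamma_k^4}{q_k}\Big]\le C+C\theta^4\,\E[\Phi].
\]
For small $\theta$ the claim follows. \qedclaim

It remains to collect the estimates. We have $b_i\in[0,1]$, and $b_i=0$ unless $R_i(N)>3$. So $\E[b_i^2]\le C\theta^4$ by Claim~II. Next we use $\bm p\le\bm q$, the orthogonality of martingale differences, \eqref{eq:chi} and Claim~III to get
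\[
\sum_{i,j}p_i\,\E[\eta_{ij}^2]\le\frac{\rho^2}T\sum_t\E\big[\|\nabla\chi_t\|_2^2\big]\le\rho^2\sum_j\E[\Gamma_j^2]\le\rho^2\Big(\E[\Phi]\sum_jq_j\Big)^{1/2}\le C\theta^2 .
\]
For a small enough universal $\theta$, the total is at most $\frac1{48}$.
\end{proof}

\section{Full colorings and Gaussian measure}

Let $\bm A_i$, $\delta$ and $\cS$ be as in Theorem~\ref{thm:signs}. Put $\bm V_i:=|\bm A_i|^{1/2}$ and $f_S(i):=\bm1_S(i)\,\mathrm{sign}(\bm A_i)$, so that $\bm V_if_S(i)\bm V_i=\bm1_S(i)\bm A_i$. By Theorem~\ref{thm:haussler} the multipliers $f_S$ have dimension at most $6D$. Hence Theorem~\ref{thm:main} provides a random vector $\bm z$ in the closed convex set
\[
Q:=\Big\{\bm x\in\R^m:\Big\|\sum_{i\in S}x_i\bm A_i\Big\|_{\op}\le C_0\sqrt{D\delta}\ \ \forall S\in\cS\Big\},
\]
where $C_0\ge1$ is a universal constant.

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
For $u\in C^1(\R^m)$ with $|u|\le1$ and $h>0$ we have
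\[
\big|\E[u(\bm z+h\bm e_i)]-\E[u(\bm z)]\big|=\Big|\int_0^h\E[u(\bm z+a\bm e_i)\psi_i]\,da\Big|\le8h .
\]
So $\bm z$ and $\bm z+\frac1{12}\bm e_i$ have total variation distance at most $\frac13$. For an integer $M\ge1$, round $\bm z$ down to the grid $\frac1{12M}\mathbb Z^m$. Rounding commutes with these shifts and cannot increase the distance. By Theorem~\ref{thm:KL} with $\bm v_i=\bm e_i/72$, there is an $\bm x\in\{-1,1\}^m$ so that $\bm x/72$ is within distance $\sqrt m/M$ of $Q$. Some $\bm x$ works for infinitely many $M$, and this $\bm x$ lies in $72Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
First we bound $\gamma_m(Q)$. The relative entropy of $\bm z$ with respect to $\gamma_m$ is at least $\log(1/\gamma_m(Q))$, since $\bm z\in Q$. By the Gaussian logarithmic Sobolev inequality~\cite{Gro}, it is at most
\[
\frac12\,\E\big[\|\bm z-\E[\bm\psi\mid\bm z]\|_2^2\big]\le\frac12(\sqrt2+\sqrt{61})^2m\le43m .
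\]
Thus $\gamma_m(Q)\ge e^{-43m}$.

Now let the traces be arbitrary. Set $\delta:=n/m$ and $c_i:=1/\max\{1,\tr[|\bm A_i|]/\delta\}$, and let $Q$ be the body of the matrices $c_i\bm A_i$. The diagonal map with entries $c_i/C_0$ sends $Q$ into $K$. It is a contraction, so it does not decrease the Gaussian density. Since $\prod_ic_i\ge\exp(-\sum_i\tr[|\bm A_i|]/\delta)\ge e^{-m}$, we conclude that $\gamma_m(K)\ge C_0^{-m}e^{-44m}$.
\end{proof}

\section{From large measure to optimal sparsifiers}\label{sec:lower}

The analysis of the algorithm follows the scheme of~\cite{RR20}.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Adding $[m]$ raises the VC dimension by at most one, and restricting to $J$ does not raise it. Suppose that $\sum_is_i\bm A_i\preceq2\bm I_n$ at the start of an iteration. We apply Theorem~\ref{thm:measure} to the matrices $\frac12s_i\bm A_i$ with $i\in J$, and then Theorem~\ref{thm:partial}. For a large enough constant $C_2$, this gives a point of $K\cap[-1,1]^J$ with at least $|J|/2$ entries in $\{-1,1\}$. This point or its negative is as required in step~(4). A separation oracle for $K$ needs one eigenvalue computation per set.

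The iteration shrinks the support by a factor of $\frac34$ or better, so there are $O(\log m)$ iterations. It changes each partial sum by at most $C_2\sqrt{Dn/|J|}$ in operator norm. Summing backwards from the current iteration, the accumulated change is at most
\[
C_2\sqrt{\frac{Dn}{C_1nD/\eps^2}}\ \sum_{h\ge0}\Big(\frac34\Big)^{h/2}\le\eps
\]
if $C_1$ is large enough. Since $[m]\in\cS$, this also maintains $\sum_is_i\bm A_i\preceq2\bm I_n$.
\end{proof}

For the lower bounds, diagonal matrices and a standard construction suffice.

\begin{lemma}\label{lem:lower}
Let $M$ be even and $C\log M\le D\le M$. There is a family $\cS_0\subseteq2^{[M]}$ of at most $2^D$ sets so that every $\bm y\in\R^M$ with at least $M/2$ entries in $\{-1,1\}$ has $\max_{S\in\cS_0}|\sum_{i\in S}y_i|\ge c\sqrt{DM}$.
\end{lemma}

\begin{proof}
Fix $\bm y$ and let $\bm a\in\{-1,1\}^M$ be uniform. Apply the usual lower bound for binomial tails to $M/2$ of the $\pm1$ entries, and use symmetry for the other entries. This shows $\Pr[\langle\bm a,\bm y\rangle\ge2c\sqrt{DM}]\ge2^{-D/4}$. Halfspaces in $\R^M$ have VC dimension $M+1$. By the $\eps$-net theorem~\cite{HW}, some $O(MD2^{D/4})\le2^{D-1}$ sign vectors meet every halfspace of probability at least $2^{-D/4}$. For each of them, put the sets $\{i:a_i=1\}$ and $\{i:a_i=-1\}$ into $\cS_0$.
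\end{proof}

Take the matrices $\bm A_{(i,j)}:=\frac1M\bm e_j\bm e_j^\top$ for $(i,j)\in[M]\times[n]$ and the sets $S\times[n]$ for $S\in\cS_0$. The VC dimension is at most $D$, and $\delta=1/M$. By Lemma~\ref{lem:lower}, every signing has discrepancy at least $c\sqrt{D\delta}$. If a weight vector $\bm s$ has at most $nM/2$ nonzero entries, then for some $j$ the lemma applies to $y_i=s_{(i,j)}-1$, and the error is at least $c\sqrt{D/M}$. Choose $M$ slightly below $c^2D/\eps^2$. It follows that $\Omega(nD/\eps^2)$ terms are necessary whenever $\eps$ is below a universal constant and $D\ge C\log(1/\eps)$.

\section{Open questions}

The passage from a smooth density to a full coloring is not efficient, so the first question is algorithmic.

\begin{question}
Can the signs in Theorem~\ref{thm:signs} be found in time polynomial in $m$, $n$ and $|\cS|$? Can the sparsifier in Theorem~\ref{thm:sparse} be computed for halfspaces in $\R^k$ in time polynomial in $k$?
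\end{question}

Our lower bounds leave out the range $1\ll D\ll\log(1/\delta)$.

\begin{question}
Is the optimal bound in Theorem~\ref{thm:signs} of order $\sqrt\delta$, with a constant independent of $D$, once $\delta$ is small enough in terms of $D$?
\end{question}

Finally, Lemma~\ref{lem:chain} needs polynomial covering numbers, while scalar chaining only needs a finite entropy integral.

\begin{question}
Does Theorem~\ref{thm:main} hold with $\sqrt D$ replaced by $\int_0^1\sup_\mu\sqrt{1+\log N(\cF,L_2(\mu),\eps)}\,d\eps$, where $N$ denotes the covering number?
\end{question}

\appendix
\section{Deferred proofs from the preliminaries}\label{app}

By a \emph{transform} we mean a martingale $M_t=\sum_{t'\le t}\zeta_{t'}w_{t'}$ in a Euclidean space, where $w_t$ is a bounded function of $\zeta_1,\dots,\zeta_{t-1}$. We call $\sum_t\|w_t\|_2^2$ its \emph{variation}. If the variation is always at most $b^2$, then
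\begin{equation}\label{eq:tail}
\Pr\big[\max_t\|M_t\|_2\ge u\big]\le2e^{-u^2/2b^2};
\end{equation}
see Pinelis~\cite{Pin}. Indeed, since $\cosh\sqrt{\,\cdot\,}$ is convex, the average of the two numbers $\cosh\|\bm a\pm\bm w\|_2$ is at most $\cosh\|\bm a\|_2\cdot\cosh\|\bm w\|_2$. As $\zeta_t$ is symmetric, $\cosh(\lambda\|M_t\|_2)\exp(-\frac{\lambda^2}2\sum_{t'\le t}\|w_{t'}\|_2^2)$ is a supermartingale, and $\lambda=u/b^2$ gives~\eqref{eq:tail}. We need a version for many transforms with a random bound on the variation.

\begin{lemma}\label{lem:max}
Let $M^1,M^2,\dots$ be a finite list of transforms with coefficients $w^a_t$. Put
\[
W:=\max_{a,t}\|M^a_t\|_2\qquad\text{and}\qquad Y:=\max_a\Big(\log(a+1)\sum_t\|w^a_t\|_2^2\Big)^{1/2}.
\]
Then $\E[W^4]\le C\,\E[Y^4]$.
\end{lemma}

\begin{proof}
Define $Y_t$ like $Y$, but with the sums restricted to the steps up to $t$. It is nondecreasing and is determined by $\zeta_1,\dots,\zeta_{t-1}$. For $h\in\mathbb Z$, keep in each transform only the steps with $2^{h-1}<Y_t\le2^h$, and let $2^hU_h$ be the largest norm that any of these restricted transforms reaches. The $a$-th of them has variation at most $4^h/\log(a+1)$.

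If there is no step with $Y_t>2^{h-1}$, then $U_h=0$. Otherwise condition on the history before the first such step. By~\eqref{eq:tail}, the event $U_h\ge u$ then has probability at most $2\sum_{a\ge1}(a+1)^{-u^2/2}$. Hence $\E[U_h^8]\le C\Pr[Y>2^{h-1}]$. Moreover,
\[
W\le\sum_{h:2^h<2Y}2^hU_h\le C\sqrt Y\,\sup_h2^{h/2}U_h .
\]
By Cauchy--Schwarz, $\E[W^4]\le C\,\E[Y^4]^{1/2}\big(\sum_h2^{4h}\,\E[U_h^8]\big)^{1/2}\le C\,\E[Y^4]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Take nets $\cF_0=\{f_0\},\cF_1,\dots,\cF_T$. By the assumption on $T$ we have $\cF_T=\cF$. For $L\in[T]$, call $(f,g)$ a \emph{pair of level $L$} if $f,g\in\cF_L\cup\cF_{L-1}$ and $d(f,g)\le3\cdot2^{-L}$. For each such pair and each
\[
\beta\in\Big\{\frac14-\frac i{8L}:i\in[L]\Big\},
\]
consider the transform $2^{\beta L}(u_t(f)-u_t(g))$, keeping only the rounds $r$ with $\alpha_r\ge\beta$. These rounds form an initial segment. The exponents $\alpha_r$ have spacing $\frac1{8T}$ and $L\le T$, so the variation of this transform is at most
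\[
\frac{C\sigma^2}T\sum_{r:\alpha_r\ge\beta}4^{-(\alpha_r-\beta)L}\le\frac{C\sigma^2}L .
\]
List first $u_t(f_0)$, whose variation is at most $\sigma^2$, and then all the transforms above by increasing level. A transform of level $L$ gets an index of at most $2^{CDL}$. Therefore $Y^2\le CD\sigma^2$ in Lemma~\ref{lem:max}, and $\E[W^4]\le CD^2\,\E[\sigma^4]$.

It remains to show that $\|u_t\|_{d,\alpha}\le CW$ for every $t$, where $\alpha:=\alpha(t)$. For each level $L$, one of the values $\beta$ lies in $[\alpha-\frac1{8L},\alpha]$. Hence every pair of level $L$ satisfies $\|u_t(f)-u_t(g)\|_2\le2W2^{-\alpha L}$. Let $f^{(L)}$ be a point of $\cF_L$ closest to $f$. Then $(f^{(L)},f^{(L-1)})$ is a pair of level $L$. Summing a geometric series and using $\alpha\ge\frac18$, we get
\[
\|u_t(f)-u_t(f^{(L)})\|_2\le CW2^{-\alpha L}\qquad\text{for }0\le L\le T.
\]
For $L=0$ this gives $\|u_t(f)\|_2\le CW$. For $f\ne g$ choose $L$ with $2^{-L-1}<d(f,g)\le2^{-L}$. If $L=0$, then $f^{(L)}=g^{(L)}$, and otherwise these two points form a pair of level $L$. In both cases $\|u_t(f)-u_t(g)\|_2\le CW2^{-\alpha L}\le CW\,d(f,g)^\alpha$.
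\end{proof}

\end{document}
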